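\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[A central limit theorem in the abelian group problem]{A central limit theorem for the error term in the enumeration of finite abelian groups and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

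\begin{abstract}
Let $\Delta(x)$ be the error term in the asymptotic formula for the number of non-isomorphic abelian groups of order at most $x$. It is shown, unconditionally, that $\Delta(x)/(x^{1/6}\sqrt{\log x})$ has a Gaussian limiting distribution whose variance is an explicit Euler product. This determines the typical size of $\Delta(x)$, the density of the set where it is positive, and its absolute moments of every order less than $2$. The proof rests on a Vorono\"{\i}-type formula for $\Delta(x)$ and on the transformation between sums with the phases $z/q$ and $2\sqrt{nz}$. Among the intermediate results is the bound $o(Q^2\log Q)$ in the spacing problem of Robert and Sargos for reciprocals.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $a(n)$ denote the number of isomorphism classes of abelian groups of order $n$. This function is multiplicative, and $a(p^k)$ is the number of partitions of $k$. Hence
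\begin{equation*}
F(s):=\sum_{n=1}^\infty\frac{a(n)}{n^s}=\zeta(s)\zeta(2s)\zeta(3s)\cdots\qquad(\re(s)>1).
\end{equation*}
The abelian group problem asks for the behavior of the error term
\begin{equation*}
\Delta(x):=\sum_{n\le x}a(n)-\sum_{j=1}^{6}C_jx^{1/j},\qquad C_j:=\prod_{k\ne j}\zeta(k/j).
\end{equation*}
The first main term was found by Erd\H{o}s and Szekeres \cite{es} in 1934, the second by Kendall and Rankin \cite{kr}, and the third by Richert \cite{richert}. After a long series of improvements, Robert and Sargos \cite{rs} reached $\Delta(x)\ll x^{1/4+\epsilon}$. See also Liu \cite{liu}.

The expected exponent is $1/6$. Ivi\'c \cite{ivic86} came close to it in mean square, and Heath-Brown \cite{hbab} attained it by proving that
\begin{equation}\label{hbms}
\int_1^X\Delta^2(x)\,dx\ll X^{4/3}(\log X)^{89}.
\end{equation}
In the other direction, this integral is $\Omega(X^{4/3}\log X)$; see \cite{br} and \cite{ivic87}.

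For several other classical error terms, the whole value distribution is known. Heath-Brown \cite{hbdist} obtained the following result.

\textit{Let $\Delta_2(x)$ and $\Delta_3(x)$ be the error terms in the divisor problems attached to $\zeta^2(s)$ and $\zeta^3(s)$. Then $x^{-1/4}\Delta_2(x)$ and $x^{-1/3}\Delta_3(x)$ have limiting distributions.}

He also treated the circle problem, for which Bleher, Cheng, Dyson and Lebowitz \cite{bcdl} showed that the limit is not Gaussian. In these problems the Vorono\"{\i} series has square summable coefficients, so that a bounded number of its terms approximates the error term. Gaussian laws were found by Hughes and Rudnick \cite{hr} for thin annuli, and by Lester and Yesha \cite{ly} for the divisor function in short intervals. There the number of relevant terms is $x^{o(1)}$, and the method of moments applies.

Neither approach is available for $\Delta(x)$. On the line $\re(s)=1/6$, the factor $\zeta(3s)$ lies on its critical line. As a result, the variance of $x^{-1/6}\Delta(x)$ diverges, and it is spread evenly over all dyadic blocks of a sum of length $x^{1/6}$. No truncation to $x^{o(1)}$ terms is possible. To the best of our knowledge, no non-degenerate limit law has been known for $\Delta(x)$ under any normalization.

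In this paper we settle the distribution problem by showing, in Theorem \ref{main}, that $\Delta(x)$ is asymptotically Gaussian. We first approximate $\Delta(x)$ by finitely many dilates of the sum $\sum q^{-1/2}\cos(2\pi z/q-\pi/4)$, where $z\asymp x^{1/3}$. The blocks of this sum are close to martingale differences, as in the theory of lacunary series \cite{ps}. The main difficulty is to prove a law of large numbers for their squares. This needs fourth moment estimates in which even the loss of one logarithm is fatal.

We build on the following earlier ideas. Large value estimates were used by Heath-Brown to prove \eqref{hbms}. Robert and Sargos \cite{rs}, and later Huang \cite{huang}, bounded spacing counts by alternating between a positivity argument and Poisson summation. We arrange this iteration so that no constant factor is lost at any step. Lower bounds for lattice point counts were derived from Ratner's theorems by Dani and Margulis \cite{dm}, and Smith \cite{smith} has recently obtained lower bounds for the number of rational points very near general hypersurfaces. We need such a bound, with the exact constant, for one cubic cone, and we prove it directly in \S\ref{cone}.

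\section{Main results}\label{mr}

We begin with the constant in our limit law. Put
\begin{equation*}
\sigma_1:=\tfrac56,\qquad\sigma_2:=\tfrac23,\qquad\sigma_j:=\tfrac j6\quad(j\ge3),
\end{equation*}
write $e(u):=e^{2\pi iu}$, and define
\begin{equation}\label{sing}
\mathfrak S:=\prod_p\left(1-\frac1p\right)\int_0^1\prod_{j=1}^\infty\left|1-\frac{e(j\theta)}{p^{\sigma_j}}\right|^{-2}d\theta,\qquad
\mathfrak c:=\frac{2^{1/3}}{36\pi^2}\,\mathfrak S.
\end{equation}
The product converges to a positive number by Lemma \ref{euler} below.

\begin{theorem}\label{main}
For every real $u$,
\begin{equation*}
\lim_{X\to\infty}\frac1X\operatorname{meas}\left\{2\le x\le X:\ \frac{\Delta(x)}{x^{1/6}\sqrt{\mathfrak c\log x}}\le u\right\}=\frac1{\sqrt{2\pi}}\int_{-\infty}^ue^{-t^2/2}\,dt.
\end{equation*}
\end{theorem}

\begin{corollary}\label{moments}
Each of the sets $\{x:\Delta(x)>0\}$ and $\{x:\Delta(x)<0\}$ has density $1/2$. Moreover, for $0<p<2$,
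\begin{equation*}
\int_1^X|\Delta(x)|^p\,dx\sim\frac{(2\mathfrak c)^{p/2}\,\Gamma\left(\frac{p+1}2\right)}{\sqrt\pi\,(1+p/6)}\,X^{1+p/6}(\log X)^{p/2}.
\end{equation*}
\end{corollary}

Theorem \ref{main} follows from the next two theorems. Let $h=(h_1,h_2,h_4,h_5,\dots)$ run over the sequences of positive integers, indexed by $j\ne3$, in which all but finitely many terms equal $1$. Put
\begin{equation*}
\gamma(h):=\prod_{j\ne3}h_j^{-\sigma_j},\qquad\rho(h):=\left(\frac{h_1h_2^2}{h_4^4h_5^5h_6^6\cdots}\right)^{1/3}.
\end{equation*}
Let $\cH(Y)$ be the finite set of those $h$ for which $h_1,h_2,h_4,h_5,h_6$ and $\prod_{j\ge7}h_j^j$ are all at most $Y$. For $\alpha>0$, define
\begin{equation*}
g(\alpha):=\begin{cases}(ab)^{-1/2}&\text{if $\alpha=a/b$ with coprime positive integers $a,b$},\\0&\text{if $\alpha$ is irrational}.\end{cases}
\end{equation*}
We use the notation
\begin{equation*}
z:=3(x/4)^{1/3},\qquad Z:=3(X/4)^{1/3},\qquad\kappa:=\frac{2^{1/6}}{\pi\sqrt3}.
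\end{equation*}
Our Vorono\"{\i}-type formula reads as follows.

\begin{theorem}\label{voronoi}
For fixed $Y\ge1$ and $X\le x\le2X$, define $E_Y(x)$ by
\begin{equation*}
\frac{\Delta(x)}{x^{1/6}}=\kappa\sum_{h\in\cH(Y)}\gamma(h)\sum_{q\le\sqrt Z}\frac1{\sqrt q}\cos\left(\frac{2\pi\rho(h)z}q-\frac\pi4\right)+E_Y(x).
\end{equation*}
Then, with an absolute implied constant,
\begin{equation*}
\limsup_{X\to\infty}\frac1{X\log X}\int_X^{2X}E_Y^2(x)\,dx\ll\sum_{h,h'\notin\cH(Y)}\gamma(h)\gamma(h')\,g\left(\frac{\rho(h)}{\rho(h')}\right).
\end{equation*}
The right-hand side is finite and tends to $0$ as $Y\to\infty$.
\end{theorem}

\begin{theorem}\label{clt}
Fix positive numbers $\rho_1,\dots,\rho_k,\gamma_1,\dots,\gamma_k$, a real number $\phi$, and $\lambda>1$. Put $\mathfrak s:=\sum_{i,i'}\gamma_i\gamma_{i'}g(\rho_i/\rho_{i'})$. If $z$ is uniformly distributed on $[Z,\lambda Z]$, then
\begin{equation*}
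\frac1{\sqrt{\log Z}}\sum_{i=1}^k\gamma_i\sum_{q\le\sqrt Z}\frac1{\sqrt q}\cos\left(\frac{2\pi\rho_iz}q+\phi\right)
\end{equation*}
converges in distribution, as $Z\to\infty$, to the normal law with mean $0$ and variance $\mathfrak s/4$.
\end{theorem}

One of the fourth moment estimates behind Theorem \ref{clt} has the following consequence.

\begin{corollary}\label{spacing}
As $Q\to\infty$, the number of quadruples of integers $q_1,q_2,q_3,q_4\in[Q,2Q]$ with
\begin{equation*}
\left|\frac1{q_1}+\frac1{q_2}-\frac1{q_3}-\frac1{q_4}\right|\le Q^{-3}
\end{equation*}
is $o(Q^2\log Q)$.
\end{corollary}

The bound of Robert and Sargos \cite{rs} for this count is $O(Q^{2+\epsilon})$, and that of Huang \cite{huang} is $O(Q^2\exp(c\sqrt{\log Q}))$. Our proof of Theorem \ref{main} also covers the three-dimensional divisor problem which underlies the abelian group problem.

\begin{corollary}\label{d123}
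Theorem \ref{main} remains true if $\Delta(x)$ is replaced by
\begin{equation*}
\sum_{n_1n_2^2n_3^3\le x}1-\zeta(2)\zeta(3)x-\zeta(\tfrac12)\zeta(\tfrac32)x^{1/2}-\zeta(\tfrac13)\zeta(\tfrac23)x^{1/3}
\end{equation*}
and the product over $j$ in \eqref{sing} is restricted to $j\le3$.
\end{corollary}

\section{Preliminaries}\label{prelim}

We have $\zeta(s)=\chi(s)\zeta(1-s)$, where, by Stirling's formula,
\begin{equation}\label{stirling}
\chi(\sigma+it)=\left(\frac t{2\pi}\right)^{\frac12-\sigma-it}e^{i(t+\pi/4)}\left(1+O(t^{-1})\right)\qquad(t\ge1).
\end{equation}
The $k$-th derivative of the error term is $O_k(t^{-k-1})$. Fix a smooth function $V:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Poisson summation gives the standard approximation
\begin{equation}\label{approx}
\zeta(\sigma+it)=\sum_{n=1}^\infty\frac{V(n/M)}{n^{\sigma+it}}+O_A(t^{-A})\qquad\left(\tfrac12\le\sigma\le1,\ t\ge1,\ \tfrac t3\le M\ll t\right).
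\end{equation}
We need the fourth moment \cite[Chapter VII]{titch} and the twelfth moment \cite{hb12},
\begin{equation}\label{zmom}
\int_0^T|\zeta(\tfrac12+it)|^4\,dt\ll T^{1+\epsilon},\qquad\int_0^T|\zeta(\tfrac12+it)|^{12}\,dt\ll T^{2+\epsilon}.
\end{equation}
By \cite[Theorem 5.14]{titch} and convexity, for $t\ge1$,
\begin{equation}\label{zmu}
\zeta(\tfrac12+it)\ll t^{\frac16+\epsilon},\quad\zeta(\tfrac23+it)\ll t^{\frac1{10}+\epsilon},\quad\zeta(\tfrac56+it)\ll t^{\frac1{30}+\epsilon},\quad\zeta(1+it)\ll t^\epsilon.
\end{equation}
If the real numbers $\theta_n$ are $\delta$-separated and $I$ is an interval, then \cite{mv}
\begin{equation}\label{mv}
\int_I\Big|\sum_nc_ne(\theta_nt)\Big|^2dt\le(|I|+\delta^{-1})\sum_n|c_n|^2.
\end{equation}
Huxley's large values theorem \cite{huxley}, \cite[Chapter 9]{ik} shows that if $N\le T^{O(1)}$ and $\sum_{n\le N}|c_n|^2\ll_\epsilon T^\epsilon$, then
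\begin{equation}\label{hux}
\operatorname{meas}\Big\{0\le t\le T:\Big|\sum_{n\le N}c_nn^{-it}\Big|\ge U\Big\}\ll T^\epsilon\left(NU^{-2}+NTU^{-6}\right).
\end{equation}

We use two facts about the space $\mathrm{SL}_4(\R)/\mathrm{SL}_4(\Z)$ of unimodular lattices. Let $\mathbf H\subset\mathrm{SL}_4(\R)$ be a closed subgroup isomorphic to $\mathrm{SO}(2,1)^\circ$. Let $\{a_P\}_{P>0}$ and $\{u_\alpha\}_{\alpha\in\R}$ be a diagonalizable and a unipotent one-parameter subgroup of $\mathbf H$ such that $a_Pu_\alpha a_P^{-1}=u_{P\alpha}$.

\begin{theorem}\label{ratner}
\textup{(a) (Ratner \cite{ratner}; see \cite[Proposition 3.2]{shah91} for the rationality.)} The closure of $\mathbf H\Z^4$ is $\mathbf L\Z^4$ for a closed connected subgroup $\mathbf L\supset\mathbf H$ whose Lie algebra is defined over $\Q$.

\textup{(b) (Shah \cite[Theorem 1.4]{shah96}.)} Suppose that the orbit $\mathbf H\Lambda$ of a lattice $\Lambda$ is dense. If $\alpha$ is distributed according to an absolutely continuous probability measure, then the law of $a_Pu_\alpha\Lambda$ tends to the invariant probability measure as $P\to\infty$.
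\end{theorem}

The last result that we quote is the martingale central limit theorem of McLeish \cite[Theorem 2.3]{mcleish}.

\begin{theorem}\label{mcl}
Let $(X_{n,j})$ be a martingale difference array. Suppose that $\E\max_jX_{n,j}^2$ is bounded, and that $\max_j|X_{n,j}|\to0$ and $\sum_jX_{n,j}^2\to v$ in probability, where $v>0$ is a constant. Then $\sum_jX_{n,j}$ converges in distribution to the normal law with mean $0$ and variance $v$.
\end{theorem}

The following transformation is a smooth form of van der Corput's $B$-process. Let $w$ be a smooth function supported in $[1/C,C]$. For $Q,N>0$, put
\begin{equation*}
\mathcal S:=\sum_{q=1}^\infty\frac{w(q/Q)}{\sqrt q}\,e\left(\frac{Q^2N}q\right),\qquad
\mathcal S^*:=\sum_{n=1}^\infty\frac{w(\sqrt{N/n})}{\sqrt{2n}}\,e\left(2Q\sqrt{nN}\right),
\end{equation*}
and let $\mathcal S_0$ be obtained from $\mathcal S$ by replacing the sum by the integral over $q>0$.

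\begin{lemma}\label{trans}
There is $c_1=c_1(C)>0$ such that the following hold. The implied constants depend on $w$ only through $C$ and bounds for its derivatives.

\textup{(a)} If $Q,N\gg1$, then $\mathcal S=e(1/8)\mathcal S^*+O(Q^{-1}N^{-1/2})$.

\textup{(b)} We always have $\mathcal S_0\ll\sqrt Q/(1+QN)$. If $Q\gg1$ and $N\le c_1$, then $\mathcal S=\mathcal S_0+O(1)$.

\textup{(c)} If $N\gg1$ and $Q\le c_1$, then $\mathcal S^*\ll1+\sqrt N/(1+QN)$.
\end{lemma}

\begin{proof}
By Poisson summation,
\begin{equation*}
\mathcal S=\sqrt Q\sum_{n\in\Z}\int_0^\infty v^{-1/2}w(v)\,e\big(Q(N/v+nv)\big)\,dv.
\end{equation*}
If $n/N\notin[1/(2C^2),2C^2]$, two integrations by parts bound the integral by $O(Q^{-2}(N+|n|)^{-2})$. For the other $O(N)$ values of $n$, we apply stationary phase at $v=\sqrt{N/n}$. This gives $e(1/8)$ times the $n$-th term of $\mathcal S^*$, with an error $O(\sqrt Q(QN)^{-3/2})$. Part (a) follows.

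The term $n=0$ is $\mathcal S_0$, which we bound trivially or by one integration by parts. If $N$ is small, every integer $n$ is of the first kind. This proves (b). Part (c) follows in the same way from Poisson summation in $n$, since the phase has derivative at most $CQ\le1/2$.
\end{proof}

\begin{lemma}\label{euler}
We have $\sum_{h,h'}\gamma(h)\gamma(h')g(\rho(h)/\rho(h'))=\mathfrak S$, and $1\le\mathfrak S<\infty$.
\end{lemma}

\begin{proof}
Suppose that $\alpha^3=\prod_pp^{m_p}$. Then $g(\alpha)=\prod_pp^{-|m_p|/6}$ if $3$ divides every $m_p$, and $g(\alpha)=0$ otherwise. Hence our series of non-negative terms is an Euler product. Its factors agree with those in \eqref{sing} because
\begin{equation*}
\sum_{l\in\Z}p^{-|l|/2}e(3l\theta)=\left(1-p^{-1}\right)\big|1-p^{-1/2}e(3\theta)\big|^{-2}.
\end{equation*}
The integral in \eqref{sing} is the sum of $p^{-\sum\sigma_j(k_j+k_j')}$ over all pairs of sequences of non-negative integers with $\sum jk_j=\sum jk_j'<\infty$. Since $\sigma_3=1/2$ and $\sigma_j\ge2/3$ for $j\neq3$, it equals $1+p^{-1}+O(p^{-7/6})$. Thus the product converges.
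\end{proof}

\section{New results on a product of zeta functions}\label{zeta}

Define
\begin{equation*}
B(t):=\zeta(\tfrac56-it)\zeta(\tfrac23-2it)\prod_{j\ge4}\zeta(\tfrac j6+ijt),\qquad B_Y(t):=\sum_{h\in\cH(Y)}\gamma(h)\rho(h)^{3it}.
\end{equation*}
Then, for $s=1/6+it$,
\begin{equation}\label{factor}
F(s)=\chi(s)\chi(2s)\zeta(\tfrac12+3it)B(t).
\end{equation}
The estimate \eqref{hbms} comes from the second moment of $\zeta(\frac12+3it)B(t)$. We need a slightly higher moment.

\begin{lemma}\label{higher}
For $T\ge2$, we have $\int_T^{2T}|\zeta(\frac12+3it)B(t)|^{100/49}\,dt\ll T^{1+\epsilon}$.
\end{lemma}

\begin{proof}
Let $0\le u\le1$. We show that, outside a subset of $[T,2T]$ of measure $O(T^{1-u+\epsilon})$,
\begin{equation}\label{lv}
|\zeta(\tfrac12+3it)B(t)|^2\ll T^{49u/50+\epsilon}.
\end{equation}
By \eqref{zmu}, the left-hand side is always $O(T^{13/15+\epsilon})$. Hence \eqref{lv} gives the lemma after a dyadic decomposition of the values.

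Let $\sigma\in\{2/3,5/6\}$ and $T\le t\le10T$. By \eqref{approx} and a dyadic partition of unity,
\begin{equation*}
\zeta(\sigma+it)=\sum_NN^{\frac12-\sigma}D_N(t)+O(1),\qquad D_N(t):=\sum_n\psi_\sigma(n/N)n^{-\frac12-it},
\end{equation*}
where $N=T^\nu\ll T$ runs over powers of $2$, and $\psi_\sigma$ is a fixed smooth function supported in $[1/2,2]$. By Mellin inversion, $D_N(t)$ is bounded by $O(1)$ plus the convolution of $|\zeta(\frac12+it)|$ with a fixed rapidly decaying function. So $D_N$ also satisfies the twelfth moment bound in \eqref{zmom}. We combine this with the trivial bound, and with \eqref{hux} applied to $D_N^2$ and $D_N^3$. Outside a set of measure $O(T^{1-u+\epsilon})$, we obtain $D_N(t)\ll T^w$ for every $N$, where
\begin{equation*}
w:=\min\left\{\frac{1+u}{12},\ \frac\nu2,\ w_2,\ w_3\right\},\qquad w_k:=\max\left\{\frac\nu2-\frac{1-u}{2k},\ \frac\nu6+\frac u{6k}\right\}.
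\end{equation*}

According to which term attains the maximum in $w_2$, either $w-\nu/6\le u/12$ or
\begin{equation*}
w-\frac\nu6\le\frac13\left(\frac\nu3-\frac{1-u}4\right)+\frac23\left(\frac{1+u}{12}-\frac\nu6\right)=\frac{5u-1}{36}.
\end{equation*}
Similarly, $w_3$ shows that $w-\nu/3$ is at most one of
\begin{equation*}
\frac12\left(\frac u{18}-\frac\nu6\right)+\frac12\cdot\frac\nu6=\frac u{36},\qquad
\frac23\left(\frac\nu6-\frac{1-u}6\right)+\frac13\left(\frac{1+u}{12}-\frac\nu3\right)=\frac{5u-3}{36}.
\end{equation*}
Together with \eqref{zmom} and \eqref{zmu}, this gives $\zeta(\sigma+it)\ll T^{v_\sigma+\epsilon}$ outside a set of measure $O(T^{1-u+\epsilon})$, where
\begin{equation*}
v_{1/2}=\min\left\{\frac u4,\frac{1+u}{12}\right\},\quad v_{2/3}=\max\left\{\frac u{12},\frac{5u-1}{36}\right\},\quad v_{5/6}=\begin{cases}u/36&\text{if }u\le3/4,\\1/30&\text{if }u>3/4.\end{cases}
\end{equation*}
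The factors of $B(t)$ with $j\ge6$ contribute $O(T^\epsilon)$. On the intervals $[0,\frac12]$, $[\frac12,\frac34]$ and $(\frac34,1]$, the sum $2v_{1/2}+4v_{2/3}+4v_{5/6}$ equals
\begin{equation*}
\frac{17u}{18},\qquad\frac{15u+1}{18},\qquad\frac{13u+1}{18}+\frac2{15}
\end{equation*}
respectively. In each case it is at most $49u/50$, which proves \eqref{lv}.
\end{proof}

\begin{lemma}\label{short}
There is an absolute constant $c_0>0$ such that, for $2\le Y\le T^{1/24}$,
\begin{equation*}
\int_T^{2T}|\zeta(\tfrac12+3it)|^2|B(t)-B_Y(t)|^2\,dt\ll T^{1+\epsilon}Y^{-c_0}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_p$ refer to the uniform probability measure on $[T,2T]$, and write $\zeta$ for $\zeta(\frac12+3it)$. We regard $B$ as a product of six factors, namely the zeta factors with $j=1,2,4,5,6$ and the product over $j\ge7$. Then $B_Y$ is the product of their truncations at $Y$.

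By \eqref{approx} and \eqref{mv}, each of the five zeta factors and its truncation have $L^2$ norm $O(1)$, and their difference has $L^2$ norm $O(Y^{-1/6})$. The Dirichlet series of $\prod_{j\ge7}\zeta(js)$ converges absolutely at $s=3/20$. Hence the sixth factor is bounded and differs from its truncation by $O(Y^{-1/60})$. Telescoping and H\"older's inequality give
\begin{equation*}
\|\zeta\cdot(B-B_Y)\|_{2/7}\ll T^\epsilon Y^{-1/60}.
\end{equation*}
Since $Y^{24}\le T$, \eqref{mv} shows that each truncation has $L^{48}$ norm $O(1)$. Thus $\|B_Y\|_8\ll1$. By \eqref{zmom} and Lemma \ref{higher}, we deduce that $\|\zeta\cdot(B-B_Y)\|_{100/49}\ll T^\epsilon$. As $2/7<2<100/49$, one more application of H\"older's inequality completes the proof.
\end{proof}

\section{Proof of the Vorono\"{\i}-type formula}\label{vor}

In this section $X\le x\le2X$ and $Y_1:=X^\delta$, where $\delta>0$ is a sufficiently small absolute constant. We have $|\cH(Y_1)|\ll Y_1^6$. For $h\in\cH(Y_1)$, the numerator and the denominator of $\rho(h)^3$ are at most $Y_1^{16}$. Define
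\begin{equation*}
S(y):=\sum_{q=1}^\infty\frac1{\sqrt q}\,V\left(\frac{3q^2}{2\pi y}\right)e\left(\frac yq\right).
\end{equation*}
The oscillation in the next lemma comes from the factor $\chi(s)\chi(2s)$, as in Wigert's summation formula \cite{wigert} for the coefficients of $\zeta(s)\zeta(2s)$.

\begin{lemma}\label{long}
We have
\begin{equation*}
\frac{\Delta(x)}{x^{1/6}}=\kappa\re\Big(e(-1/8)\sum_{h\in\cH(Y_1)}\gamma(h)S(\rho(h)z)\Big)+E(x),\qquad\int_X^{2X}E^2(x)\,dx\ll X.
\end{equation*}
\end{lemma}

\begin{proof}
For $y>0$,
\begin{equation*}
\frac1{2\pi i}\int_{(2)}y^se^{s^2/X^2}\frac{ds}s=\one_{y\ge1}+O\left(e^{-X^2(\log y)^2/4}\right).
\end{equation*}
Let $\mathcal L$ be the line $\re(s)=1/6$ with the segment $|t|\le1$ replaced by a path which passes to the right of $1/6$ and stays in $\re(s)\le1/6+1/100$. Since $a(n)\ll n^\epsilon$, moving the contour to $\mathcal L$ gives
\begin{equation*}
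\Delta(x)=\frac1{2\pi i}\int_{\mathcal L}F(s)e^{s^2/X^2}x^s\frac{ds}s+O(X^{1/6}).
\end{equation*}
Let $U:=X^{1/100}$. The same integral with the weight $e^{s^2/U^2}$ is $O(X^{1/6})$. Indeed, we may move it to $\re(s)=3/20$, where $F(s)\ll(1+|t|)^{3/2}$ by convexity, and $X^{3/20}U^{3/2}\le X^{1/6}$. We may therefore replace the weight by
\begin{equation*}
\omega(s):=e^{s^2/X^2}-e^{s^2/U^2}\ll\min\left(|s|^2U^{-2},\,e^{-t^2/X^2}\right).
\end{equation*}
As $F(s)\ll(1+|t|)^{3/2}$ on $\mathcal L$, the ranges $|t|\le2X^{1/400}$ and $|t|\ge X^2/2$ now contribute $O(X^{1/6})$. We remove them by a smooth cutoff. From \eqref{stirling} and \eqref{factor},
\begin{equation}\label{line}
\frac{\Delta(x)}{x^{1/6}}=\frac{2^{-1/3}}{\pi^{3/2}}\re\int_0^\infty\frac{\Omega(t)}{\sqrt t}\,e^{i\vartheta(t)}\zeta(\tfrac12+3it)B(t)x^{it}\,dt+O(1),\qquad\vartheta(t):=3t-t\log\frac{t^3}{2\pi^3}.
\end{equation}
Here $\Omega$ is smooth and supported in $[X^{1/400},X^2]$, it satisfies $t^k\Omega^{(k)}(t)\ll_k1$, and $\Omega(t)=1+O(1/t)$ for $X^{1/50}\le t\le X^{1/2}$.

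By Plancherel's theorem in the variable $\log x$ and Lemma \ref{short}, replacing $B$ by $B_{Y_1}$ in \eqref{line} introduces an error of mean square $O(1)$. It remains to evaluate, for each $\rho=\rho(h)$, the integral
\begin{equation*}
J:=\int_0^\infty\frac{\Omega(t)}{\sqrt t}\,e^{i\vartheta(t)}\zeta(\tfrac12+3it)(\rho^3x)^{it}\,dt.
\end{equation*}
By \eqref{approx}, we may replace $\zeta(\frac12+3it)$ by $\sum_qV(q/t)q^{-1/2-3it}$. The phase of the $q$-th term is $\vartheta(t)+t\log(\rho^3x/q^3)$. Its derivative is $3\log(t_q/t)$, where $t_q:=2\pi\rho z/(3q)$, and its value at $t_q$ is $3t_q$.

We decompose the range of $t$ smoothly and dyadically. A piece $t\asymp T$ on which $|\log(t_q/t)|\gg1$ contributes $O_A(T^{-A})$, and it vanishes unless $q\ll T$. These pieces are negligible because $T\gg X^{1/400}$. The remaining pieces occur only if $q\ll\sqrt{\rho z}$, and then $X^{1/50}\le t_q\le X^{1/2}$. By stationary phase, they contribute
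\begin{equation*}
q^{-1/2}\left(\sqrt{2\pi/3}\;V(q/t_q)\,e^{i(3t_q-\pi/4)}+O(t_q^{-1})\right).
\end{equation*}
Summing over $q$, we get $J=\sqrt{2\pi/3}\,e(-1/8)S(\rho z)+O((\rho z)^{-1/4})$. The errors add up to $O(Y_1^{O(1)}X^{-1/12})=O(1)$. Finally, $2^{-1/3}\pi^{-3/2}\sqrt{2\pi/3}=\kappa$.
\end{proof}

\begin{lemma}\label{tail}
For every subset $\cH'$ of $\cH(Y_1)$,
\begin{equation*}
\frac1Z\int_Z^{2Z}\Big|\sum_{h\in\cH'}\gamma(h)S(\rho(h)z)\Big|^2dz\ll1+\log X\sum_{h,h'\in\cH'}\gamma(h)\gamma(h')\,g\left(\frac{\rho(h)}{\rho(h')}\right).
\end{equation*}
\end{lemma}

\begin{proof}
We split $S(\rho z)$ by means of the weight $V(q/Z^{1/3})$, and apply Lemma \ref{trans}(a) to the smooth dyadic blocks with $q\ge Z^{1/3}$. This gives
\begin{equation*}
S(\rho z)=\sum_q\frac{V(q/Z^{1/3})}{\sqrt q}\,e\left(\frac{\rho z}q\right)+e(1/8)\sum_n\frac{1-V\big(\sqrt{\rho z/n}/Z^{1/3}\big)}{\sqrt{2n}}\,e\left(2\sqrt{\rho nz}\right)+O(Z^{-1/4}).
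\end{equation*}
Both sums have length at most $Y_1^{O(1)}Z^{1/3}$. We estimate their contributions separately, by inserting a smooth majorant of $[Z,2Z]$ and expanding the square. Integration by parts shows that a term is negligible unless
\begin{equation*}
\left|\frac\rho q-\frac{\rho'}{q'}\right|\le Z^{-1+\frac1{24}}\qquad\text{or}\qquad\left|\sqrt{\rho n}-\sqrt{\rho'n'}\right|\le Z^{-\frac12+\frac1{24}}
\end{equation*}
respectively. Put $\alpha:=\rho/\rho'$. In both cases, apart from negligible terms, the pair $h,h'$ contributes at most a constant times
\begin{equation}\label{pairs}
\gamma(h)\gamma(h')\sum_{\substack{1\le m,m'\le Z\\|\alpha m-m'|\le Z^{-1/4}}}(mm')^{-1/2}.
\end{equation}

If $\alpha$ is rational, its denominator is $Y_1^{O(1)}$. Hence $m'=\alpha m$, and the sum in \eqref{pairs} is $O(g(\alpha)\log X)$.

If $\alpha$ is irrational, then $|\alpha^3m^3-m'^3|\ge Y_1^{-O(1)}$ for all integers $m\ge1$ and $m'$. Hence $|\alpha m-m'|\ge Y_1^{-O(1)}m^{-2}$. We apply this to the pairs in \eqref{pairs} and to their differences. It follows that the values of $m$ exceed $Y_1^{-O(1)}Z^{1/8}$ and are separated by the same amount. So the sum is $O(Y_1^{O(1)}Z^{-1/8}\log Z)$, and all such pairs $h,h'$ together contribute $O(1)$.
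\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{voronoi}}]
Apply Lemma \ref{long}, and then Lemma \ref{tail} with $\cH'=\cH(Y_1)\setminus\cH(Y)$. For fixed $\rho$ and $z\asymp Z$, the sum $S(\rho z)$ differs from $\sum_{q\le\sqrt Z}q^{-1/2}e(\rho z/q)$ only in terms with $q\asymp\sqrt Z$. By partial summation and the second derivative test \cite[Theorem 5.9]{titch}, the difference is $O_\rho(1)$. This proves the stated bound. The last assertion follows from Lemma \ref{euler}.
\end{proof}

\section{Lattice points near a cubic cone}\label{cone}

For $\mathbf x\in(0,\infty)^4$, let
\begin{equation*}
\Phi(\mathbf x):=\frac1{x_1}+\frac1{x_2}-\frac1{x_3}-\frac1{x_4}.
\end{equation*}
We write $\delta(\Phi)\,d\mathbf x$ for the surface measure on the cone $\Phi=0$ divided by $|\nabla\Phi|$.

\begin{proposition}\label{lower}
For every continuous function $f\ge0$ on $(0,\infty)^4\times\R$,
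\begin{equation}\label{lowereq}
\liminf_{P\to\infty}\frac1{P^2}\sum_{\mathbf q\in\mathbb N^4}f\left(\frac{\mathbf q}P,\,P^2\Phi\Big(\frac{\mathbf q}P\Big)\right)\ge\iint f(\mathbf x,\tau)\,\delta(\Phi)\,d\mathbf x\,d\tau.
\end{equation}
\end{proposition}

The proof uses the fact that the cone is swept out by quadratic cones, each of which carries an action of $\mathrm{SO}(2,1)^\circ$. We make the unimodular change of variables
\begin{equation*}
(d,v,d',v'):=(x_2-x_3,\ x_3,\ x_4-x_1,\ x_1).
\end{equation*}
If $dd'\ne0$, then $\Phi=\Psi/(\ell\ell')$, where
\begin{equation*}
\ell:=v+\frac{v^2}d,\qquad\ell':=v'+\frac{v'^2}{d'},\qquad\Psi:=\ell-\ell'.
\end{equation*}
For $\beta\ne0,-1$, put $\mu:=(2\beta+1)v'-\beta^2d'$, and define the linear maps
\begin{align*}
A_\beta(d,v,d',v')&:=(d,\ v,\ v-\mu,\ v'-\beta d'),\\
u_\alpha(y_0,y_1,y_2,y_3)&:=(y_0,\ y_1-\alpha y_0,\ y_2+2\alpha y_1-\alpha^2y_0,\ y_3),\\
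a_P(y_0,y_1,y_2,y_3)&:=(y_0/P,\ y_1,\ Py_2,\ y_3).
\end{align*}
Then $|\det A_\beta|=|\beta(\beta+1)|$ and $a_Pu_\alpha a_P^{-1}=u_{P\alpha}$. The maps $a_P$ and $u_\alpha$ belong to the group $\mathbf H\cong\mathrm{SO}(2,1)^\circ$ which acts on the first three coordinates and preserves $y_0y_2+y_1^2$. A direct calculation shows that
\begin{equation}\label{psiid}
\Psi=y_2+\frac{y_1^2}d-\frac{y_3^2}{d'}\qquad\text{if }\mathbf y=u_\alpha A_\beta(d,v,d',v').
\end{equation}

\begin{lemma}\label{dense}
If $\beta$ is transcendental, then $\mathbf HA_\beta\Z^4$ is dense in the space of lattices of covolume $|\beta(\beta+1)|$.
\end{lemma}

\begin{proof}
By Theorem \ref{ratner}(a), it suffices to consider a Lie algebra $\mathfrak l\subset\mathfrak{sl}_4(\R)$ which is defined over $\Q$ and contains the Lie algebra of $A_\beta^{-1}\mathbf HA_\beta$, and to show that $\mathfrak l=\mathfrak{sl}_4(\R)$. We write matrices as linear vector fields. Let
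\begin{equation*}
D:=\frac{\partial_{d'}+\beta\partial_{v'}}{\beta(\beta+1)},
\end{equation*}
so that $D\mu=1$ and $D(v'-\beta d')=0$. The fields $-y_0\partial_{y_1}+2y_1\partial_{y_2}$ and $2y_1\partial_{y_0}-y_2\partial_{y_1}$ in the Lie algebra of $\mathbf H$ correspond to the elements
\begin{equation*}
\mathcal X:=-d\,\partial_v-(d+2v)D,\qquad\mathcal Y:=2v\,\partial_d+(\mu-v)(\partial_v+D)
\end{equation*}
of $\mathfrak l$. Their entries lie in $\Q(\beta)$. A rational linear form which vanishes on $\mathfrak l$ therefore vanishes on $\mathcal X$ and $\mathcal Y$ identically in $\beta$. So $\mathfrak l$ contains every coefficient of their Laurent expansions at $\beta=\infty$.

Now $D=\beta^{-1}\partial_{v'}+\beta^{-2}(\partial_{d'}-\partial_{v'})+\cdots$. From $\mathcal X$, we obtain $d\,\partial_v$, $(d+2v)\partial_{v'}$ and $(d+2v)\partial_{d'}$. Taking brackets with $d\,\partial_v$ and subtracting, we find that $v\,\partial_{v'},v\,\partial_{d'}\in\mathfrak l$. Next,
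\begin{equation*}
\mathcal Y=-\beta^2d'\partial_v+\beta\left(2v'\partial_v-d'\partial_{v'}\right)+O(1).
\end{equation*}
Since $[d'\partial_v,v\,\partial_{v'}]=d'\partial_{v'}$, we get $d'\partial_v,v'\partial_v\in\mathfrak l$. Hence $\mathfrak l$ contains the algebra $\mathfrak{sl}_3$ in the variables $v,d',v'$. This algebra contains $\mathcal Y-2v\,\partial_d$, and so $v\,\partial_d\in\mathfrak l$. Together with $d\,\partial_v$, these elements generate $\mathfrak{sl}_4(\R)$.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{lower}}]
The part of the cone where $dd'=0$ has measure zero. By monotone convergence, we may assume that $f$ has compact support in the region $dd'\ne0$. The measure in \eqref{lowereq} is unchanged if $\Phi$ and $\tau$ are both multiplied by $\ell\ell'$. So it suffices to prove \eqref{lowereq} with $\Psi$ in place of $\Phi$. Note that $P^2\Psi(\mathbf q/P)=P\Psi(\mathbf q)$.

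We parametrize the cone by
\begin{equation*}
\mathbf x(\alpha,\beta,y_0):=(y_0,\ \alpha y_0,\ y_0',\ \beta y_0'),\qquad y_0':=\frac{\alpha(\alpha+1)}{\beta(\beta+1)}\,y_0,
\end{equation*}
in the coordinates $(d,v,d',v')$. If $v=\alpha d$ and $v'=\beta d'$, then $\Psi=\alpha(\alpha+1)d-\beta(\beta+1)d'$. Therefore
\begin{equation}\label{leray}
\delta(\Psi)\,d\mathbf x=\frac{|y_0y_0'|}{|\beta(\beta+1)|}\,dy_0\,d\alpha\,d\beta.
\end{equation}
Fix $\epsilon>0$ and put $f^\epsilon:=\max(f-\epsilon,0)$. Let $k\ge0$ be a continuous function on $\R^2$ with compact support and integral $1$. Define
\begin{equation*}
f_{\alpha,\beta}(\mathbf y):=|y_0y_0'|\,k(y_1,y_3)\,f^\epsilon\left(\mathbf x(\alpha,\beta,y_0),\ y_2+\frac{y_1^2}{y_0}-\frac{y_3^2}{y_0'}\right).
\end{equation*}
Extended by zero, this is a continuous function of $(\alpha,\beta,\mathbf y)$ with compact support.

Let $\mathbf q=(d,v,d',v')\in\Z^4$, and suppose that $f_{\alpha,\beta}(a_Pu_\alpha A_\beta\mathbf q)\ne0$. Then the last three coordinates of $u_\alpha A_\beta\mathbf q$ are bounded, and so $\mathbf x(\alpha,\beta,d/P)=\mathbf q/P+O(1/P)$. By \eqref{psiid}, the second argument of $f^\epsilon$ is $P\Psi(\mathbf q)+O(1/P)$. For large $P$, the uniform continuity of $f$ gives
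\begin{equation*}
f_{\alpha,\beta}(a_Pu_\alpha A_\beta\mathbf q)\le\frac{|dd'|}{P^2}\,k(v-\alpha d,\,v'-\beta d')\,f\left(\frac{\mathbf q}P,P\Psi(\mathbf q)\right).
\end{equation*}
Integrating over $\alpha,\beta$ and summing over $\mathbf q$, we obtain
\begin{equation*}
\frac1{P^2}\sum_{\mathbf q}f\left(\frac{\mathbf q}P,P\Psi(\mathbf q)\right)\ge\iint\sum_{\mathbf y\in a_Pu_\alpha A_\beta\Z^4}f_{\alpha,\beta}(\mathbf y)\,d\alpha\,d\beta.
\end{equation*}

Fix a transcendental $\beta$. The sum $\sum_{\mathbf y\in\Lambda}f_{\alpha,\beta}(\mathbf y)$ is a non-negative continuous function of $(\alpha,\Lambda)$, and $f_{\alpha,\beta}(\mathbf 0)=0$. By Lemma \ref{dense}, Theorem \ref{ratner}(b) and Siegel's mean value theorem \cite{siegel}, the lower limit of the integral over $\alpha$ is at least
\begin{equation*}
\frac1{|\beta(\beta+1)|}\iint f_{\alpha,\beta}(\mathbf y)\,d\mathbf y\,d\alpha.
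\end{equation*}
Fatou's lemma in $\beta$ and \eqref{leray} now give the lower bound $\iint f^\epsilon\,\delta(\Psi)\,d\mathbf x\,d\tau$. Finally, let $\epsilon\to0$.
\end{proof}

\section{New results on fourth moments of sums with reciprocal frequencies}\label{fourth}

Let $\rho_i$, $\gamma_i$ and $\mathfrak s$ be as in Theorem \ref{clt}, and let $W\ge0$ be a smooth function with compact support in $(0,\infty)$. In this section, implied constants may depend on these data. Define
\begin{align*}
G(Q,N)&:=\sum_{i=1}^k\gamma_i\sum_{q=1}^\infty\frac1{\sqrt q}\,W\left(\frac q{\rho_iQ}\right)e\left(\frac{\rho_iQ^2N}q\right),\\
G^*(Q,N)&:=\sum_{i=1}^k\gamma_i\sum_{n=1}^\infty\frac1{\sqrt{2n}}\,W\left(\sqrt{\frac N{\rho_in}}\right)e\left(2Q\sqrt{\rho_inN}\right),\qquad\fv:=\mathfrak s\int_0^\infty W^2(v)\frac{dv}v.
\end{align*}
Trivially, $G\ll\sqrt Q$ and $G^*\ll\sqrt N$. Lemma \ref{trans} applies to the $i$-th terms, with $w(v)=W(v/\rho_i)$ and with $\rho_iN$ in place of $N$. We fix $c>0$ so small that $G=0$ for $Q\le c$, that $G^*=0$ for $N\le c$, and that parts (b) and (c) of that lemma apply when $N\le c$ and $Q\le c$ respectively.

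Let $\varphi(u):=e^{-\pi u^2}$, and let $\xi,\eta$ be independent random variables with density $2\varphi$ on $(0,\infty)$. For $K,Q_0,N_0\ge1$, we write $Q=\xi Q_0$ and $N=\eta N_0$, and define
\begin{equation*}
H:=|G(Q,K^2N)\,G(KQ,N)|^2,\qquad\cM_K(Q_0,N_0):=\E H,\qquad\cI_K(Q_0,N_0):=\E\left(H\one_{Q,N\ge c}\right).
\end{equation*}
We define $H^*$, $\cM_K^*$ and $\cI_K^*$ in the same way with $G^*$ in place of $G$. The two factors of $H$ are two blocks of the sum in Theorem \ref{clt}, taken at the same point $z=K^2Q^2N$.

\subsection{An iteration without loss}

\begin{lemma}\label{mono}
The function $\cM_K$ is non-increasing in $N_0$, and $\cM_K^*$ is non-increasing in $Q_0$. Moreover, uniformly in $K,Q_0,N_0\ge1$,
\begin{gather}
0\le\cM_K-\cI_K\ll\frac1{N_0}+\frac{Q_0}{KN_0},\qquad0\le\cM_K^*-\cI_K^*\ll\frac{N_0}{Q_0},\label{mainterms}\\
\cI_K-\cI_K^*\ll\frac1K+\frac{N_0}{Q_0},\qquad\sqrt{\cI_K}-\sqrt{\cI_K^*}\ll Q_0^{-1/3}.\label{bulk}
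\end{gather}
\end{lemma}

\begin{proof}
For fixed $Q$, we have $H=\sum_\theta c_\theta e(\theta N)$, a finite sum with $c_\theta=c_{-\theta}\ge0$. Its mean over $\eta$ is $\sum_\theta c_\theta\varphi(\theta N_0)$, which is non-increasing in $N_0$. The same argument applies to $H^*$ as a function of $Q$.

Suppose that $N<c\le Q$. Lemma \ref{trans}(b) gives $|G(KQ,N)|^2\ll1+KQ(1+KQN)^{-2}$. For each $i$, the frequencies of $G(Q,K^2N)$ in the variable $N$ are separated by $\gg K^2$. Hence \eqref{mv} gives $\int_I|G(Q,K^2N)|^2\,dN\ll|I|+K^{-2}$ for every interval $I$. Using $I=[0,c]$ for the first term and intervals of length $1/(KQ)$ for the second, we obtain $\int_0^cH\,dN\ll1+Q/K$. The density of $N$ is at most $2/N_0$, and so the first bound in \eqref{mainterms} follows.

Suppose that $Q<c\le N$. Then $|G^*(KQ,N)|^2\ll N$, and $\int_0^c|G^*(Q,K^2N)|^2\,dQ\ll1$ by Lemma \ref{trans}(c). This gives the second bound.

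Finally, let $Q,N\ge c$. The error in Lemma \ref{trans}(a) is $O(1/(KQ\sqrt N))$ for both factors. In both $H$ and $H^*$, the first factor is $O(\sqrt Q)$ and the second is $O(\sqrt N)$. Therefore
\begin{equation*}
\sqrt H-\sqrt{H^*}\ll\frac{\sqrt Q+\sqrt N}{KQ\sqrt N}\ll\frac1{\sqrt Q},\qquad H-H^*\ll\frac1K\left(1+\sqrt{\frac NQ}\right).
\end{equation*}
Since $\E\sqrt{\eta/\xi}<\infty$ and $\E(Q^{-1}\one_{Q\ge c})\ll Q_0^{-2/3}$, these estimates and Minkowski's inequality imply \eqref{bulk}.
\end{proof}

If $Q_0\asymp\sqrt KN_0$, Lemma \ref{mono} shows that $\cM_K-\cM_K^*\ll K^{-1/2}+N_0^{-1}$. We may thus use the two monotonicity properties in turn. For $1\le b\le2$ and $N\ge1$,
\begin{equation*}
\cM_K(b\sqrt KN,bN)\le\cM_K(b\sqrt KN,N),\qquad\cM_K^*(b\sqrt KN,N)\le\cM_K^*(\sqrt KN,N),
\end{equation*}
and hence $\cM_K(b\sqrt KN,bN)\le\cM_K(\sqrt KN,N)+O(K^{-1/2}+N^{-1})$. Iterating, we find that, for $N_2\ge N_1\ge1$,
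\begin{equation}\label{iterate}
\max(\cM_K,\cM_K^*)(\sqrt KN_2,N_2)\le\cM_K^*(\sqrt KN_1,N_1)+O\left(\frac{\log2N_2}{\sqrt K}+\frac1{N_1}\right).
\end{equation}

\subsection{Distant blocks}

Let $\fv(N)$ be the constant term of the trigonometric polynomial $Q\mapsto|G^*(Q,N)|^2$. Thus
\begin{equation*}
\fv(N)=\sum_{i,i'}\gamma_i\gamma_{i'}\sum_{\rho_in=\rho_{i'}n'}\frac1{2\sqrt{nn'}}\,W^2\left(\sqrt{\frac N{\rho_in}}\right).
\end{equation*}
If $\rho_i/\rho_{i'}=a/b$ in lowest terms, the inner sum runs over $(n,n')=(bl,al)$ with $l\ge1$. It follows that $\fv(N)\ll1$, and that $\fv(N)\to\fv$ as $N\to\infty$.

\begin{lemma}\label{second}
Fix a Schwartz function $\psi$ and a real number $\theta$. As $Q_0,M\to\infty$,
\begin{equation*}
\int_{\R}\psi(u)\,|G^*(uQ_0,M)|^2\,e\big(2\theta uQ_0\sqrt M\big)\,du\longrightarrow\one_{\theta=0}\,\fv\int_\R\psi.
\end{equation*}
If $\theta=0$, the integral is bounded for $Q_0\ge1$ and $M>0$.
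\end{lemma}

\begin{proof}
Expand the square and fix $i,i'$. The indices satisfy $n,n'\asymp M$. Put $r(n):=(\sqrt{\rho_in}+\theta)^2/\rho_{i'}$. If $\theta=0$ or $M$ is large, the term $(n,n')$ contributes
\begin{equation*}
\ll M^{-1}\left(1+Q_0|n'-r(n)|\right)^{-2}.
\end{equation*}
This gives the boundedness. The sequence $r(n)$ is uniformly distributed modulo $1$ if $\theta\ne0$, by the second derivative test, and also if $\theta=0$ and $\rho_i/\rho_{i'}$ is irrational. In these cases the total is $o(1)$. In the remaining case, the terms with $n'\ne r(n)$ contribute $O(Q_0^{-2})$. The terms with $n'=r(n)$, summed over $i$ and $i'$, give $\fv(M)\int\psi$.
\end{proof}

\begin{proposition}\label{distant}
For every $\epsilon>0$ there is $C(\epsilon)$ such that, for $K,Q_0,N_0\ge C(\epsilon)$,
\begin{equation*}
\cI_K(Q_0,N_0)\le\fv^2+O\left(\epsilon+K^{-1/2}\log N_0\right),
\end{equation*}
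where the implied constant is independent of $\epsilon$.
\end{proposition}

\begin{proof}
Fix $N>c$ and put $M=K^2N$. Then
\begin{equation*}
|G^*(KQ,N)|^2=\fv(N)+\sum_{\theta\ne0}c_\theta\,e\big(2\theta Q\sqrt M\big),
\end{equation*}
where the finitely many $\theta$ and $c_\theta$ do not depend on $K$ or $Q$. By Lemma \ref{second} with $\psi=\varphi$, the mean of $H^*$ over $\xi$ tends to $\fv\,\fv(N)$ as $K,Q_0\to\infty$. By the same lemma and the trivial bound, this mean is always $O(N)$. Dominated convergence gives $\cM_K^*(Q_0,N_1)\to\fv\,\E\,\fv(\eta N_1)$ for each fixed $N_1$. We may therefore fix $N_1\ge1/\epsilon$ such that
\begin{equation}\label{start}
\cM_K^*(Q_0,N_1)\le\fv^2+\epsilon\qquad\text{for all sufficiently large $K$ and $Q_0$}.
\end{equation}

Now let $K,Q_0,N_0$ be large in terms of $\epsilon$ and $N_1$. If $Q_0\le\sqrt KN_1$, Lemma \ref{mono} gives
\begin{equation*}
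\cI_K(Q_0,N_0)\le\cM_K(Q_0,N_1)\le\cM_K^*(Q_0,N_1)+O(\epsilon),
\end{equation*}
and \eqref{start} applies. If $\sqrt KN_1<Q_0\le\sqrt KN_0$, then $\cI_K(Q_0,N_0)\le\cM_K(Q_0,Q_0/\sqrt K)$. If $Q_0>\sqrt KN_0$, then
\begin{equation*}
\cI_K(Q_0,N_0)\le\cI_K^*(Q_0,N_0)+O(K^{-1/2})\le\cM_K^*(\sqrt KN_0,N_0)+O(K^{-1/2}).
\end{equation*}
In the last two cases, the result follows from \eqref{iterate} and \eqref{start}.
\end{proof}

\subsection{A single block}

We now take $K=1$ and omit the subscript. By \eqref{iterate},
\begin{equation}\label{logbound}
\cM^*(N,N)\ll\log2N.
\end{equation}
This bound just fails to be sufficient. The additional saving comes from Proposition \ref{lower}.

\begin{proposition}\label{single}
As $\min(Q_0,N_0)\to\infty$, we have $\cI(Q_0,N_0)=o(\log N_0)$.
\end{proposition}

\begin{proof}
By Minkowski's inequality, we may assume that $k=1$, $\gamma_1=1$ and $\rho_1=\rho$. Fix $R\ge2$. We first show that
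\begin{equation}\label{gain}
\cI(RN_0,2N_0)\le\cI(RN_0,N_0)+o(1)\qquad(N_0\to\infty).
\end{equation}
Put $P:=RN_0$. Let $G_0$ be obtained from $G$ by replacing the sum over $q$ by an integral, and let $\cM_0:=\E|G_0(Q,N)|^4$. We claim that
\begin{equation}\label{split}
\cM=\cI+\cM_0+o(1)\qquad\text{at $(P,N_0)$ and at $(P,2N_0)$}.
\end{equation}
Lemma \ref{trans}(b) gives $|G_0|^4\ll Q^2(1+QN)^{-4}$. Hence $\cM_0\ll R$, and the complement of the event $\{N<c\le Q\}$ contributes $O(1/N_0)$ to $\cM_0$. This event has probability $O(1/N_0)$, and on it $G=G_0+O(1)$. So \eqref{split} follows from Minkowski's inequality.

Expanding the fourth power and averaging over $\eta$, we obtain
\begin{align*}
\cM(P,N_0)-\cM(P,2N_0)&=\frac1{P^2}\sum_{\mathbf q}f\left(\frac{\mathbf q}P,P^2\Phi\Big(\frac{\mathbf q}P\Big)\right),\\
\cM_0(P,N_0)-\cM_0(P,2N_0)&=P^2\int f\left(\mathbf x,P^2\Phi(\mathbf x)\right)d\mathbf x,
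\end{align*}
where
\begin{equation*}
f(\mathbf x,\tau):=\E\left[\left\{\varphi\left(\frac{\rho\xi^2\tau}R\right)-\varphi\left(\frac{2\rho\xi^2\tau}R\right)\right\}\prod_{i=1}^4x_i^{-1/2}W\left(\frac{x_i}{\rho\xi}\right)\right]\ge0.
\end{equation*}
The second difference tends to $\iint f\,\delta(\Phi)\,d\mathbf x\,d\tau$. Indeed, the corresponding limit holds for each fixed $\xi$ by the coarea formula. The substitution $\mathbf x\mapsto\xi\mathbf x$ bounds the contribution of a given $\xi$ by $O(R\xi)$, so dominated convergence applies. By Proposition \ref{lower}, the lower limit of the first difference is at least the same integral. In view of \eqref{split}, this proves \eqref{gain}.

If $Q_0\ge N_0$, then $\cI^*(Q_0,N_0)\ll\log2N_0$ by \eqref{logbound} and monotonicity. The second bound in \eqref{bulk} then gives $\cI-\cI^*=o(1)$ as $N_0\to\infty$. Using Lemma \ref{mono} and then \eqref{gain}, we get
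\begin{align*}
\cI(2RN_0,2N_0)&\le\cM^*(RN_0,2N_0)+o(1)\\
&\le\cI(RN_0,2N_0)+O(1/R)+o(1)\le\cI(RN_0,N_0)+O(1/R)+o(1).
\end{align*}
It follows that $\limsup_{N\to\infty}\cI(RN,N)/\log N\ll1/R$, with an implied constant independent of $R$.

For general $Q_0,N_0$, put $N':=\min(N_0,Q_0/R)$. We use the monotonicity of $\cM$ if $N'=Q_0/R$, and that of $\cM^*$ if $N'=N_0$. In either case Lemma \ref{mono} gives $\cI(Q_0,N_0)\le\cI(RN',N')+O(R)$. Since $R$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of the limit theorems}\label{proofs}

\subsection{Proof of Theorem \ref{clt}}

Let $L$ be a large parameter, which is fixed until the last step. Choose a smooth function $W$ with values in $[0,1]$, supported in $[1,e^{L-\sqrt L}]$ and equal to $1$ on $[e,e^{L-\sqrt L-1}]$. Then $\fv=\mathfrak s(L+O(\sqrt L))$. Let $j$ run over the integers with $Z^{1/L}\le e^{jL}\le Z^{1/2-1/L}$. Their number $J$ satisfies $JL\sim(\frac12-\frac2L)\log Z$. For $\xi>0$, put
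\begin{equation*}
Q_j:=\xi e^{jL},\qquad G_j:=G(Q_j,z/Q_j^2),\qquad g_j:=\re(e^{i\phi}G_j).
\end{equation*}
As a function of $z$, the block $G_j$ is a trigonometric polynomial with frequencies in $[e^{\sqrt L}/Q_{j+1},\,1/Q_j]$.

\begin{lemma}\label{lln}
Let $\xi$ and $z$ be independent and uniformly distributed on $[1,2]$ and $[Z,\lambda Z]$. As $Z\to\infty$, we have $J^{-1}\sum_jg_j^2\to\fv/2$ and $J^{-1}\max_jg_j^2\to0$ in probability.
\end{lemma}

\begin{proof}
Write $z=\xi^2\eta Z$. The law of $(\xi,\eta)$ is then independent of $Z$, and it is absolutely continuous with respect to the law used in \S\ref{fourth}. So it suffices to prove the lemma for the latter law, which we use in this proof. We have $G_j=G(\xi e^{jL},\eta Ze^{-2jL})$.

The event $\mathcal A:=\{\xi,\eta\ge1/\log Z\}$ has probability $1-o(1)$. For $j\le j'$ and large $Z$,
\begin{equation*}
\E\left(\one_{\mathcal A}|G_jG_{j'}|^2\right)\le\cI_K(e^{jL},Ze^{-2j'L}),\qquad K=e^{(j'-j)L}.
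\end{equation*}
Both arguments of $\cI_K$ are at least $Z^{1/L}$. By Proposition \ref{single}, uniformly in $j$,
\begin{equation}\label{lind}
\E\left(\one_{\mathcal A}|G_j|^4\right)=o(J).
\end{equation}
Summing over $j$ gives the assertion about the maximum.

Let $\Sigma:=J^{-1}\sum_j|G_j|^2$, and fix a large integer $m$. By \eqref{lind} and the Cauchy--Schwarz inequality, the pairs with $|j-j'|\le m$ contribute $o(1)$ to $\E(\one_{\mathcal A}\Sigma^2)$. By Proposition \ref{distant}, the other pairs contribute at most $\fv^2+O_L(\epsilon+e^{-mL/2})$, provided that $e^{mL}\ge C(\epsilon)$. Therefore $\limsup\E(\one_{\mathcal A}\Sigma^2)\le\fv^2$.

On the other hand, $\E(\one_{\mathcal A}|G_j|^2)\ge\fv-o(1)$ uniformly in $j$. To see this, restrict $\eta$ to a compact subset of $(0,\infty)$, replace $G$ by $G^*$ using Lemma \ref{trans}(a), and apply Lemma \ref{second} with $\theta=0$ to smooth minorants of $2\varphi$ with compact support in $(0,\infty)$. Consequently $\E(\one_{\mathcal A}(\Sigma-\fv)^2)\to0$.

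Since $g_j^2=\frac12|G_j|^2+\frac12\re(e^{2i\phi}G_j^2)$, it remains to show that $J^{-1}\sum_jG_j^2\to0$ in probability. Let $\psi(\xi,\eta)\ge0$ be smooth with compact support in $(0,\infty)^2$. On its support, for $j<j'$, all frequencies of $G_j^2\,\overline{G_{j'}^2}$ in the variable $z$ exceed $Z^{-1/2}$, and the coefficients have sum $O(Z)$. Integration by parts in $\eta$ shows that $\E(\psi\,G_j^2\,\overline{G_{j'}^2})\ll Z^{-1}$. Together with \eqref{lind}, this gives $\E(\psi|\sum_jG_j^2|^2)=o(J^2)$, as required.
\end{proof}

From now on, $\xi$ and $z$ are as in the statement of Lemma \ref{lln}, and $\|\cdot\|$ is the corresponding $L^2$ norm. Implied constants are independent of $L$, and $Z$ is large in terms of $L$. Let $\mathcal T$ be the double sum in Theorem \ref{clt}. For each $i$, the frequencies $\rho_i/q$ with $q\le\sqrt Z$ are separated by $\gg1/Z$. The reciprocals of those $q$ at which no weight $W(q/(\rho_iQ_j))$ equals $1$ have sum $O(L^{-1/2}\log Z)$. So \eqref{mv} gives
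\begin{equation}\label{gaps}
\Big\|\mathcal T-\sum_jg_j\Big\|^2\ll L^{-1/2}\log Z.
\end{equation}
If $\tilde g_j$ denotes the termwise primitive of $g_j$ with respect to $z$, then \eqref{mv} also gives
\begin{equation}\label{norms}
\|g_j\|\ll\sqrt L,\qquad\|g_j'\|\ll\sqrt L\,e^{-jL},\qquad\|\tilde g_j\|\ll\sqrt L\,e^{(j+1)L-\sqrt L}.
\end{equation}

For $l\in\Z$, let $\delta_l$ be the largest number of the form $2^{-m}(\lambda-1)Z$, with an integer $m\ge0$, which does not exceed $e^{lL-\sqrt L/2}$. Let $\cF_l$ be the $\sigma$-algebra generated by $\xi$ and by the partition of $[Z,\lambda Z]$ into intervals of length $\delta_l$. These $\sigma$-algebras increase as $l$ decreases. The operators $\Pi_l:=\E(\cdot\mid\cF_l)-\E(\cdot\mid\cF_{l+1})$ are mutually orthogonal projections, and
\begin{equation*}
g_j=\sum_{l\in\Z}\Pi_lg_j+\E(g_j\mid\xi),\qquad\E(g_j\mid\xi)\ll Z^{-1}\sum_{q\le\sqrt Z}\sqrt q\ll Z^{-1/4}.
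\end{equation*}
If $l<j$, Poincar\'e's inequality gives $\|\Pi_lg_j\|\ll\delta_{l+1}\|g_j'\|$. If $l>j$ and $\Pi_l\ne0$, then $\delta_l\asymp e^{lL-\sqrt L/2}$. On an interval $I$ of length $\delta_l$, the mean of $g_j$ is at most $2\delta_l^{-1}\sup_I|\tilde g_j|$ in absolute value, and $\sup_I\tilde g_j^2\le\delta_l^{-1}\int_I\tilde g_j^2+2\int_I|\tilde g_jg_j|$. Hence
\begin{equation*}
\|\Pi_lg_j\|^2\le\|\E(g_j\mid\cF_l)\|^2\ll\delta_l^{-2}\|\tilde g_j\|^2+\delta_l^{-1}\|\tilde g_j\|\,\|g_j\|.
\end{equation*}
In both cases \eqref{norms} yields
\begin{equation*}
\|\Pi_lg_j\|\ll\sqrt L\,e^{-\sqrt L/4}\,e^{-(|l-j|-1)L/2}\qquad(l\ne j).
\end{equation*}
Put $d_j:=\Pi_jg_j$. Taken in decreasing order of $j$, these are martingale differences. For each $m\ne0$, the functions $\Pi_{j+m}g_j$ are orthogonal as $j$ varies. Summing over $m$ by the triangle inequality, we conclude that
\begin{equation}\label{mart}
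\Big\|\sum_j(g_j-d_j)\Big\|^2+\sum_j\|g_j-d_j\|^2\ll e^{-\sqrt L/2}\log Z.
\end{equation}

Finally, let $L\to\infty$ with $Z$ so slowly that the preceding estimates and the conclusions of Lemma \ref{lln} remain valid. Then $J\fv/2\sim\frac{\mathfrak s}4\log Z$. By Lemma \ref{lln} and \eqref{mart},
\begin{equation*}
\frac1{\log Z}\sum_jd_j^2\to\frac{\mathfrak s}4,\qquad\frac1{\log Z}\max_jd_j^2\to0
\end{equation*}
in probability. Also, $\E\max_jd_j^2\le\sum_j\|g_j\|^2\ll\log Z$. Theorem \ref{mcl} shows that $\sum_jd_j/\sqrt{\log Z}$ tends in distribution to the normal law with mean $0$ and variance $\mathfrak s/4$. By \eqref{gaps} and \eqref{mart}, so does $\mathcal T/\sqrt{\log Z}$. \qed

\subsection{Proof of Theorem \ref{main}}

Fix $1<\lambda\le2$, and let $x$ be uniformly distributed on $[X,\lambda X]$. Then $z/Z$ has a fixed continuous density on $[1,\lambda^{1/3}]$. Approximating this density by step functions, we see that Theorem \ref{clt} holds for this distribution of $z$ as well. Moreover, $\log Z\sim\frac13\log X$. So the main term in Theorem \ref{voronoi}, divided by $\sqrt{\log X}$, tends in distribution to the centered normal law with variance
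\begin{equation*}
\frac{\kappa^2}{12}\sum_{h,h'\in\cH(Y)}\gamma(h)\gamma(h')\,g\left(\frac{\rho(h)}{\rho(h')}\right).
\end{equation*}
As $Y\to\infty$, this variance tends to $\kappa^2\mathfrak S/12=\mathfrak c$ by Lemma \ref{euler}. At the same time, the limiting mean square of $E_Y(x)/\sqrt{\log X}$ tends to $0$ by Theorem \ref{voronoi}. Hence $\Delta(x)/(x^{1/6}\sqrt{\mathfrak c\log x})$ tends in distribution to the standard normal law on $[X,\lambda X]$. A dyadic decomposition of $[2,X]$ completes the proof. \qed

\section{Applications}\label{appl}

\begin{proof}[Proof of Corollary \textup{\ref{moments}}]
The assertion about the signs is immediate from Theorem \ref{main}. Theorem \ref{voronoi} with $Y=1$ and \eqref{mv} show that
\begin{equation}\label{ms}
\int_X^{2X}\Delta^2(x)\,dx\ll X^{4/3}\log X.
\end{equation}
Thus, for $p<2$, the functions $|\Delta(x)/(x^{1/6}\sqrt{\mathfrak c\log x})|^p$ are uniformly integrable on the intervals $[X,\lambda X]$. Their means therefore tend to the Gaussian moment $2^{p/2}\Gamma(\frac{p+1}2)/\sqrt\pi$. Now divide $[\epsilon X,X]$ into such intervals, and use \eqref{ms} and H\"older's inequality on $[1,\epsilon X]$. Letting $X\to\infty$, then $\lambda\to1$ and $\epsilon\to0$, we obtain the formula.
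\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{spacing}}]
In \S\ref{fourth}, take $K=k=\rho_1=\gamma_1=1$, and let $W=1$ on $[1/2,2]$. Every term in the expansion of $\cM(Q,Q)$ is non-negative after averaging over $\eta$. Each quadruple in question contributes $\gg Q^{-2}$ from the range $1\le\xi\le2$. The number of quadruples is therefore $O(Q^2\cM(Q,Q))$, and $\cM(Q,Q)=o(\log Q)$ by \eqref{mainterms} and Proposition \ref{single}.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{d123}}]
Delete the factors with $j\ge4$ from $F$ and $B$, and put $h_j=1$ for $j\ge4$. Lemma \ref{higher} remains true because the exponents $v_\sigma$ in its proof are non-negative. The rest of the proof of Theorem \ref{main} is unchanged.
\end{proof}

\section{Concluding remarks}\label{cr}

We have shown that the error term in the abelian group problem obeys a Gaussian law on the scale $x^{1/6}\sqrt{\log x}$. The proof leaves several questions open.

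(1) Find a rate of convergence in Theorem \ref{main}. Our argument gives none, because Theorem \ref{ratner} is qualitative.

(2) Determine for which $p>2$ the formula in Corollary \ref{moments} holds. The approximation in Theorem \ref{voronoi} is proved only in mean square.

(3) The Dirichlet series which counts finite semisimple rings is $\prod_{r,m\ge1}\zeta(rm^2s)$. It contains $\zeta(4s)$ twice, and the exponents in Lemma \ref{higher} are not strong enough to absorb the extra factor. Is the corresponding error term Gaussian as well?

(4) Corollary \ref{d123} treats the divisor problem of type $(a,b,a+b)$ with $a=1$ and $b=2$. It would be interesting to extend it to all types $(a_1,\dots,a_k)$ with $k\ge3$ and $a_k=a_1+\dots+a_{k-1}$, where the last zeta factor again lies on its critical line.

\end{document}
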